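\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{prop}[subsection]{Proposition}
\numberwithin{equation}{subsection}

\newcommand{\FF}{\mathbf F}
\newcommand{\Fb}{\overline{\mathbf F}_p}
\newcommand{\PP}{\mathbf P}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\RR}{\mathbf R}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\title[Polynomial growth of Hua's constant]{Polynomial growth of Hua's
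constant for complete exponential sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the best constant in Hua's inequality for complete exponential
sums of degree $d$ lies between $d/e$ and $d^A$, with $A$ an absolute constant.
The best upper bound known so far, due to Stechkin (1977), was exponential
in~$d$.
\end{abstract}

\maketitle

\section{Introduction}

To a polynomial $f\in\ZZ[x]$ of degree at most $d$ and a modulus $q\geq 1$ one
attaches the normalized complete sum
$$
S_f(q):=\frac1q\sum_{x=1}^{q}\exp\Big(2\pi i\,\frac{f(x)}{q}\Big).
$$
Suppose that $f$ is \emph{primitive modulo $q$}, meaning that no prime factor of
$q$ divides all coefficients of $f-f(0)$. Hua's inequality \cite{Hua}, in the
form found in \cite{Nechaev}, \cite{Chen}, \cite{Stechkin}, states that
$$
|S_f(q)|\leq H(d)\,q^{-1/d}
$$
with a constant depending only on $d$. We write $H(d)$ for the least such
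constant. The exponent $1/d$ is optimal, but the rate of growth of $H(d)$ has
remained unknown. Stechkin's bound $H(d)\leq\exp(d+O(d/\log d))$ dates from 1977
\cite{Stechkin}, and its main term has not been lowered since, see \cite{GK} and
\cite{Cochrane}.

We show that $H(d)$ grows polynomially. Thus $\log H(d)$ has the exact order
$\log d$.

The difficulty lies with prime moduli. Weil's bound is trivial for
$p\leq(d-1)^2$, and charging a factor $p^{1/d}$ to each of these primes already
costs $e^{d+o(d)}$. We prove that Hua's inequality holds with constant $1$ for
all primes beyond a constant times $d\log d$.

\subsection*{Notation}
The letter $p$ denotes a prime, $\log$ is the natural logarithm, and implied
constants are absolute. The \emph{order} of a power series is the least total
degree of its monomials. For a coherent sheaf $\cG$ we put
$\PP(\cG)=\mathrm{Proj}\,\mathrm{Sym}\,\cG$. On a projective scheme over a field,
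$\cG$ is called \emph{ample} when the tautological line bundle of $\PP(\cG)$ is
ample.

\section{The main results}

\begin{theorem}\label{main}
There is an absolute constant $A$ such that, for all $d\geq 2$,
$$
d/e<H(d)\leq d^{A}.
$$
\end{theorem}

The lower bound comes from $f(x)=x(x-1)\cdots(x-d+1)$ and $q=d!$, for which
$S_f(q)=1$ and $q^{1/d}>d/e$. The upper bound rests on the following.

\begin{theorem}\label{large}
There is an absolute constant $C\geq 4$ such that
$$
|S_f(p^m)|\leq p^{-m/d}
$$
for all $d\geq 2$, all primes $p\geq Cd\log d$, all $m\geq 1$, and all $f$ of
degree at most $d$ that are primitive modulo $p$.
\end{theorem}

\begin{cor}\label{linear}
Let $f$ be primitive modulo $q$ and of degree at most $d$, where $d\geq2$. If
$q$ has no prime factor $p$ with $d<p<Cd\log d$, then
$|S_f(q)|\ll d\,q^{-1/d}$.
\end{cor}

The example above shows that the factor $d$ in Corollary \ref{linear} is best
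possible. The conclusion of Theorem \ref{large} was obtained by Nechaev
\cite{Nechaev} and Chen \cite{Chen} for $d\geq3$ and $p>(d-1)^{2d/(d-2)}$, that
is, for $p$ beyond roughly $d^2$. Explicit bounds for $H(d)$ of size $e^{d+o(d)}$
are studied by Cochrane \cite{Cochrane}. If only monomials $f$ are allowed, the
constant is bounded, by a theorem of Shparlinski \cite{Shp}.

What is new in Theorem \ref{large} is the case $m=1$. We deduce it from a
statement on sums of values of $f$.

\begin{theorem}\label{spread}
There are absolute constants $d_0$ and $0<c<1$ with the following property. Let
$d\geq d_0$, let $L$ be an integer and $p$ a prime with
$$
\log d\leq L\leq d^{1/4},\qquad p\geq 10^5Ld,
$$
and put $r=\lceil d/L\rceil$ and $n=2r+3$. Let $f\in\FF_p[x]$ have degree $d$,
and let $I\subset\FF_p$ have at most $p/24$ elements. Then
$$
f(a_1)+\cdots+f(a_n)\in I
$$
for at most half of the points $a\in\FF_p^n$. Moreover,
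\begin{equation}\label{saving}
|S_f(p)|\leq\exp(-cL/d).
\end{equation}
\end{theorem}

For comparison, the recent estimate of Cochrane, Kydoniatis, Ostergaard, Spencer
and Wilson \cite[Theorem 5.1]{CKOSW}, valid for $p>1.0284\,d$, is
$|S_f(p)|\leq 1-1/(2d^2)$. Theorem \ref{large} requires a saving of about
$(\log p)/d$.

\section{Upper bounds for $S_f(p^m)$ for small $p$}

The next bound holds for every prime and will be used for $p<Cd\log d$. Its proof
combines Hua's localization at critical points with a measure estimate in the
spirit of Konyagin's bound for the number of roots of a congruence
\cite{Konyagin}.

\begin{prop}\label{small}
Let $f$ be primitive modulo $p$ and of degree at most $d$. Then, for all
$m\geq1$,
$$
|S_f(p^m)|\leq p^{1/(p-1)}\,(pd)^{2/d}\,p^{-m/d}.
$$
\end{prop}

\begin{proof}
Put $F=p^{-m}f$. Then $S_f(p^m)=\int_{\ZZ_p}\psi(F(x))\,dx$, with $\psi$ the
standard character of $\QQ_p/\ZZ_p$. Write $\|\cdot\|$ for the largest $p$-adic
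absolute value of the coefficients of a polynomial. To a ball $B=a+p^j\ZZ_p$, of
measure $|B|=p^{-j}$, attach $g(y)=F(a+p^jy)$ and $\lambda(B)=\|g'\|$.

Suppose that $\lambda(B)=p^l$ with $l\geq3$. For $i\geq2$, the $i$-th Taylor
coefficient of $g$ at $y\in\ZZ_p$ has valuation at least $-l-\ord_p i$. As
$i(l-1)-l\geq 2i-3\geq\ord_p i$, we get
$$
g(y+p^{l-1}z)\equiv g(y)+p^{l-1}z\,g'(y)\pmod{\ZZ_p}\qquad(y,z\in\ZZ_p).
$$
So a class $y\equiv b\bmod p$ contributes zero to the integral, unless $b$ is a
zero of the reduction of $p^lg'$. In that case the corresponding ball
$B'\subset B$ has $\lambda(B')\leq\lambda(B)/p$, and $f'$ has a root in
$\overline{\QQ}_p$ at distance less than $p|B'|$ from $B'$.

Start from $\ZZ_p$ and repeat this step as long as possible. The integral is then
reduced to a union $\Omega$ of disjoint balls $B_i$ with $\lambda(B_i)\leq p^2$.
There are at most $d$ of them, since by the ultrametric inequality two disjoint
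balls cannot be attached to the same root of $f'$. Let $R$ be the measure of
$\Omega$, so that $|S_f(p^m)|\leq R$. We may assume $R>0$. On $B_i$ one has
$|F'(x)|_p\leq p^2/|B_i|$, and concavity of the logarithm gives
\begin{equation}\label{upper}
\frac1R\int_\Omega\log|F'(x)|_p\,dx\leq\log\frac{p^2d}{R}.
\end{equation}

Write $R=p^{-j-\theta}$ with $j\in\ZZ$ and $0\leq\theta<1$. For $a\in\ZZ_p$,
$$
\frac1R\int_\Omega\ord_p(x-a)\,dx\leq\sum_{i\geq1}\min\Big(1,\frac{p^{-i}}R\Big)
=j+\frac{p^\theta}{p-1}\leq j+\theta+\frac1{p-1}.
$$
If $\alpha\in\overline{\QQ}_p$ and $a$ is a point of $\ZZ_p$ closest to $\alpha$,
then $|x-\alpha|_p\geq|x-a|_p$ on $\ZZ_p$. Hence the mean of $\log|x-\alpha|_p$
over $\Omega$ is at least the negative number $\log R-(\log p)/(p-1)$. On $\ZZ_p$
we have $|F'(x)|_p=\|F'\|\prod|x-\alpha|_p$, the product being over the integral
roots of $f'$, and $\|F'\|\geq p^m/d$. Therefore (\ref{upper}) yields
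$$
\log\frac{p^m}{d}+(d-1)\Big(\log R-\frac{\log p}{p-1}\Big)\leq\log\frac{p^2d}{R},
$$
which gives the required bound for $R$.
\end{proof}

\section{The auxiliary polynomial}\label{aux}

In Sections \ref{aux}--\ref{pos} we keep the hypotheses of Theorem \ref{spread},
with $d$ large. After scaling $f$ and $I$, we may assume that $f$ is monic. Put
$M=100d$. We will use that $5\leq L\leq r<d$, that $\log r\leq L$, and that
$p>M$.

\subsection{}\label{setup}
Let $K=\Fb(u_1,\dots,u_n,v_1,\dots,v_n)$ be a field of rational functions, and
let $X=(X_1,\dots,X_n)$ and $t$ be further variables. Define
\begin{equation}\label{path}
\gamma_i=1+u_it(1-t),\qquad X_i^*=\gamma_iX_i+v_it^3,
\end{equation}
and
$$
P(X)=\sum_{i=1}^nf(X_i),\qquad P(X^*)=\sum_{k\geq0}Y_k(X)\,t^k .
$$
Thus $Y_0=P$, and every $Y_k\in K[X]$ has degree at most $d$. We will count zeros
and poles on the curve $X_i^p=X_i^*$ $(1\leq i\leq n)$, whose points over $t=0$
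are the points of $\FF_p^n$.

Give the $n=2r+3$ variables $X_i$ the second names $w,x_0,y_0,\dots,x_r,y_r$. We
say that $w,x_0,y_0$ form \emph{block} $0$ and that $x_k,y_k$ form block $k$, for
$1\leq k\leq r$. An \emph{index} is a family
$\alpha=(\nu_k,\beta_k,\delta_k)_{0\leq k\leq r}$ of nonnegative integers with
all $\delta_k<d$. Put
$$
E_\alpha=w^{\nu_0}\,Y_1^{\nu_1}\cdots Y_r^{\nu_r}
\prod_{k=0}^rx_k^{\beta_k}y_k^{\delta_k}.
$$
Let $g_0=L$ and $g_k=\min(L,\lceil2\sqrt{r/k}\,\rceil)$ for $1\leq k\leq r$, so
that $2\leq g_k\leq L$. Define
\begin{align*}
\wt(\alpha)&=\sum_{k=1}^rk\nu_k
 +\frac rd\Big(\nu_0+\sum_{k=0}^r(\beta_k+\delta_k)\Big),\\
\kappa(\alpha)&=\sum_{k=0}^r\kappa_k,\qquad\text{where }
 \kappa_k=2g_k\beta_k+\frac{d\nu_k}{g_k}+d .
\end{align*}

\begin{lem}\label{basis}
The products $P^hE_\alpha$, for $h\geq0$ and $\alpha$ an index, form a $K$-basis
of $K[X]$. If $\cF_W$ denotes the $K[P]$-module generated by the $E_\alpha$ with
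$\wt(\alpha)\leq W$, then $Y_k\cF_W\subset\cF_{W+k}$ for all $k\geq0$.
\end{lem}

\begin{proof}
For $0\leq k\leq r$, the form of degree $d$ in $Y_k$ is
$\sum_ie_k(u_i)X_i^d$, where $e_k(u)$ is the coefficient of $t^k$ in
$(1+ut(1-t))^d$. The polynomial $e_k$ has leading term $\binom dku^k\neq0$. By
Vandermonde's determinant, the matrix of the coefficients of $y_0^d,\dots,y_r^d$
in these $r+1$ forms is invertible. So the forms, together with
$w,x_0,\dots,x_r$, freely generate the ring
$K[w,x_0,\dots,x_r,y_0^d,\dots,y_r^d]$. Hence the leading forms of the
$P^hE_\alpha$ are a basis of $K[X]$. This proves the first assertion. It also
shows that a polynomial of degree at most $N$ is a combination of basis elements
of degree at most $N$.

The second assertion is clear for $k\leq r$. Let $k>r$ and write
$E_\alpha=Y_1^{\nu_1}\cdots Y_r^{\nu_r}G$, with $G$ a monomial. Then $Y_kG$ is a
combination of products $P^hE_{\alpha'}$ with $\deg E_{\alpha'}\leq d+\deg G$.
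These satisfy $\wt(\alpha')\leq\frac rd\deg E_{\alpha'}\leq r+\frac rd\deg G$.
Therefore $Y_kE_\alpha\in\cF_{\wt(\alpha)+r}$.
\end{proof}

Call an index $\alpha$ \emph{typical} if
$$
\kappa(\alpha)\leq68\,dM\qquad\text{and}\qquad\deg E_\alpha\leq8LdM .
$$
The dimension count below adapts the interpolation with hidden derivatives of
Brakensiek, Chen, Putterman, Zhang and Zheng \cite{BCPZZ}.

\begin{prop}\label{exist}
There is a nonzero $K$-linear combination $Q$ of the products $t^sP^hE_\alpha$,
with $0\leq s<M/4$, $0\leq h<p$ and $\alpha$ typical, such that
\begin{equation}\label{ideal}
Q\in\big(P(X^*)-j,\ t^M\big)\subset K[X,t]\qquad\text{for every }j\in I .
\end{equation}
\end{prop}

\begin{proof}
Put $\Sigma=\sum_\alpha e^{-\wt(\alpha)/M}$, and give $\alpha$ the probability
$e^{-\wt(\alpha)/M}/\Sigma$. The $\nu_k$ and $\beta_k$ then have geometric
distributions. The mean of $\nu_k$ is at most $M/k$ for $k\geq1$, and the means
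of $\nu_0$ and of the $\beta_k$ are at most $dM/r\leq LM$. By the choice of the
$g_k$,
$$
\sum_{k=0}^rg_k\leq L+5r\leq6r,\qquad
\sum_{k=1}^r\frac1{kg_k}\leq\sum_{k=1}^r\Big(\frac1{kL}+\frac1{2\sqrt{rk}}\Big)
\leq3 .
$$
So the mean of $\kappa(\alpha)$ is at most $12dM+3dM+dM+(r+1)d\leq17dM$. The mean
of $\deg E_\alpha$ is at most
$$
dM(1+\log r)+(r+2)\frac{dM}r+(r+1)d\leq2LdM .
$$
By Markov's inequality, $\alpha$ is typical with probability at least $1/2$.

Let $N(W)$ be the number of indices of weight at most $W$, and $N^*(W)$ the
number of typical ones among them. Then
$$
\int_\RR N^*(W)e^{-W/M}dW\geq\tfrac12M\Sigma,\qquad
\int_\RR N(W+M)e^{-W/M}dW=eM\Sigma .
$$
Since $e<3$, we can fix $W$ with $6N^*(W)>N(W+M)$.

Let $V$ be the span of those products in the statement that have
$\wt(\alpha)\leq W$. It has dimension $MpN^*(W)/4$, and it embeds in
$$
\cM=\bigoplus_{0\leq s<M}t^s\cF_{W+s}\subset K[X,t]/(t^M).
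$$
By Lemma \ref{basis}, $\cM$ is stable under multiplication by
$$
P(X^*)-j=(P-j)+\sum_{k\geq1}t^kY_k .
$$
Modulo $(P(X^*)-j)\cM$, each element of $(P-j)t^s\cF_{W+s}$ is congruent to an
element of $\cM$ involving only higher powers of $t$. By descending induction on
$s$, the quotient $\cM/(P(X^*)-j)\cM$ is therefore spanned by the $t^sE_\alpha$
with $s<M$ and $\wt(\alpha)\leq W+s$. Its dimension is at most $MN(W+M)$. As
$$
\frac p{24}\,MN(W+M)<\dim V,
$$
some nonzero $Q\in V$ maps to zero in this quotient for every $j\in I$.
\end{proof}

\section{Upper bounds for the order of vanishing}\label{mult}

In $K(t)[X]$ consider
$$
J=(X_1^p-X_1^*,\dots,X_n^p-X_n^*),\qquad\Lambda=P(X^*)-P(X)^p\in J .
$$
This section is devoted to the following estimate.

\begin{theorem}\label{order}
Let $T>0$, and let $Q$ be a nonzero $K(t)$-linear combination of the
$P^hE_\alpha$ with $h<p$ and $\kappa(\alpha)\leq T$. If $Q\in J^\mu+(\Lambda)$,
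then $\mu<2T/p+1$.
\end{theorem}

Its use is that $\kappa(\alpha)$ is much smaller than the degree of
$P^hE_\alpha$. The factor $P^h$ is not charged at all, and $Y_k^{\nu_k}$ is
charged only the fraction $1/g_k$ of its degree. We first treat a model
situation. Put $\phi(x)=(1+x)^d-1$.

\begin{lem}\label{two}
Let $g$ be an integer with $2\leq g\leq L$, and let $\eps$ be transcendental over
$\Fb$. Then every nontrivial linear combination of the polynomials
$$
\big(\phi(x)+\eps\phi(y)\big)^\nu x^\beta y^\delta\qquad
(\nu\leq\nu^*,\ \beta\leq\beta^*,\ \delta<d)
$$
has order at most $2g\beta^*+d\nu^*/g+d$.
\end{lem}

Here and in Corollary \ref{blocks}, the assertion is that a matrix of Taylor
coefficients has full rank. So it is unaffected by extending the field of
coefficients.

\begin{proof}
Put $s=\lfloor d/g\rfloor$ and $\omega=sg$. Then $2\leq s<d$,
$d/2\leq\omega\leq d$, and $s+dg<p$. For nonzero $G\in\Fb[x,Y]$, let $\val G$ be
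the weighted order of $G(x,\phi(x)+S)$, where $x$ has weight $1$ and $S$ has
weight $\omega$. We claim that
\begin{equation}\label{valG}
\val G\leq g\deg_xG+s\deg_YG .
\end{equation}

Suppose first that $G$ has bidegree $(s',g')$ with $s'\leq s$ and $g'\leq g$.
Then $G(x,\phi(x))$ is a nontrivial combination of the powers $(1+x)^{i+dj}$ with
$i\leq s'$ and $j\leq g'$. The exponents are distinct modulo $p$. Applying powers
of $(1+x)\frac{d}{dx}$ and using Vandermonde's determinant, we find
\begin{equation}\label{zero}
\ord G(x,\phi(x))\leq s'g'+s'+g' .
\end{equation}
By linear algebra there is $F\neq0$ of bidegree at most $(s,g)$ with
$\ord F(x,\phi(x))\geq sg+s+g$. By (\ref{zero}), equality holds and the bidegree
is $(s,g)$. If $F$ were a product of factors of bidegrees $(s_1,g_1)$ and
$(s_2,g_2)$, then (\ref{zero}) would give $s_1g_2+s_2g_1=0$, and this forces one
factor to be constant. So $F$ is irreducible. Also
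$$
\omega\leq\val F\leq sg+s+g\leq2sg,
$$
so (\ref{valG}) holds for $F$.

Now let $G$ be prime to $F$, and let $\iota$ be the intersection multiplicity of
$F$ and $G$ at the origin. B\'ezout's theorem on $\PP^1\times\PP^1$ gives
$\iota\leq g\deg_xG+s\deg_YG$. The substitution $Y=\phi(x)+z^\omega$ multiplies
$\iota$ by $\omega$, and it turns $F$ and $G$ into polynomials of orders $\val F$
and $\val G$. Hence $\omega\iota\geq\val F\cdot\val G\geq\omega\val G$. Both
sides of (\ref{valG}) are additive in products, so the claim follows.

Choose a basis $(G_i)$ of the polynomials of bidegree at most $(\beta^*,\nu^*)$
for which the weighted initial forms $\overline G_i(x,S)$ of the
$G_i(x,\phi(x)+S)$ are linearly independent. Write $\eps=\rho^\omega$. The
substitution $x\mapsto\rho x$ does not change orders, so it suffices to treat the
family
$$
\rho^{-\val G_i}\,G_i\big(\rho x,\ \phi(\rho x)+\rho^\omega\phi(y)\big)\,y^\delta
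\ \in\ \Fb[\rho,x,y]\qquad(\delta<d).
$$
At $\rho=0$ it becomes the family $\overline G_i(x,\phi(y))y^\delta$. These
polynomials are linearly independent, because $1,y,\dots,y^{d-1}$ is a basis of
$\Fb[y]$ over $\Fb[\phi(y)]$. By (\ref{valG}) their degrees are at most
$$
\frac d\omega(g\beta^*+s\nu^*)+d\leq2g\beta^*+\frac{d\nu^*}g+d .
$$
So the matrix of coefficients up to this degree has full rank at $\rho=0$, and
hence for transcendental $\rho$.
\end{proof}

Let $\eps,\eps_0,\dots,\eps_r$ be algebraically independent over $\Fb$. Take
variables $\xi_1,\dots,\xi_n$, with second names $\bar w,\bar x_k,\bar y_k$ as in
\ref{setup}. Put
$$
Z_k=\phi(\bar x_k)+\eps_k\phi(\bar y_k)\quad(0\leq k\leq r),\qquad
Z=\phi(\bar w)+\eps Z_0,
$$
$$
\overline E_\alpha=\bar w^{\nu_0}Z_1^{\nu_1}\cdots Z_r^{\nu_r}
\prod_{k=0}^r\bar x_k^{\beta_k}\bar y_k^{\delta_k}.
$$
Since $\phi'(0)=d\neq0$, the elements $Z,\bar x_k,\bar y_k$ are formal
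coordinates at the origin.

\begin{cor}\label{blocks}
Every nontrivial linear combination of the $\overline E_\alpha$ with
$\kappa(\alpha)\leq T$ has order at most $2T$ on the formal hypersurface $Z=0$.
\end{cor}

\begin{proof}
On $Z=0$, the function $-d\bar w/\eps$ is a power series in $\bar x_0,\bar y_0$
with coefficients in $\Fb[\eps,\eps_0]$, and it specializes to $Z_0$ at $\eps=0$.
Ranks do not increase under specialization. So it is enough to prove the
assertion for the products
$\prod_{k=0}^rZ_k^{\nu_k}\bar x_k^{\beta_k}\bar y_k^{\delta_k}$ with
$\kappa(\alpha)\leq T$.

Fix a monomial order refining the degree. For each $k$, list the polynomials
$Z_k^{\nu_k}\bar x_k^{\beta_k}\bar y_k^{\delta_k}$ by nondecreasing $\kappa_k$.
By Lemma \ref{two}, a nontrivial combination of those with $\kappa_k\leq\theta$
has order at most $2\theta$. Subtract from each of them a combination of its
predecessors, so that the lowest monomials become pairwise distinct. Each lowest
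monomial then has degree at most the corresponding $2\kappa_k$. These
modifications do not change the span of the products with $\kappa(\alpha)\leq T$.
The modified products have pairwise distinct lowest monomials, all of degree at
most $2T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{order}]
Let $\mu\geq2T/p+1$ be an integer. We show that $Q\notin J^\mu+(\Lambda)$ by
degenerating to the model situation.

Embed $K(t)$ in the field of rational functions
$K'=\Fb(z_1,\dots,z_n,u_1,\dots,u_n,t)$ by
$$
v_i=(z_i^p-\gamma_iz_i)/t^3 .
$$
Equip $K'$ with a monomial valuation in the variables $z_i$, $u_i$, $1-t$, trivial
on $\Fb$. We call minus the valuation of an element its \emph{size}. With
$N=p(r^2+1)$, and for $X_i$ in block $l$, the sizes are chosen as follows:
$$
z_i:\ r^2+1-l^2,\qquad u_i:\ N+2dl,\qquad 1-t:\ -(N+2dr+1).
$$
Then $t$ and the $\gamma_i$ have size $0$, the $z_i$ and $u_i$ have positive
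size, and the size of $v_i$ is at most that of $u_i$. Let $\cO$ be the discrete
valuation ring of this valuation. Substitute $X_i=z_i(1+\xi_i)$.

Let $0\leq k\leq r$. The contribution of $X_i$ to $Y_k$ is an $\FF_p$-linear
combination of terms $X_i^ju_i^bv_i^{b'}$ with $j\leq d$ and $b+3b'\leq k$. The
only one of maximal size is $\binom dku_i^kX_i^d$. For $X_i$ in block $l$, its
size is
$$
d(r^2+1+k^2)+kN-d(l-k)^2,
$$
which is largest exactly when $l=k$. Consequently, after division by suitable
constants, $P-P(z)$ and $Y_k-Y_k(z)$ $(1\leq k\leq r)$ lie in $\cO[\xi]$ and
reduce to $Z$ and $Z_k$. Here $\eps$ and $\eps_k$ are the residues of
$$
(z_{x_0}/z_w)^d\qquad\text{and}\qquad(u_{y_k}/u_{x_k})^k(z_{y_k}/z_{x_k})^d,
$$
where $z_i$ and $u_i$ are indexed by the second names of the variables. They are
algebraically independent, being residues of multiplicatively independent
monomials.

Next, $X_i^*=z_i^p+\gamma_iz_i\xi_i$. So
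$$
z_i^{-p}(X_i^p-X_i^*)=\xi_i^p-\gamma_iz_i^{1-p}\xi_i
$$
reduces to $\xi_i^p$, and $\Lambda'=z_w^{-pd}\Lambda$ reduces to $-Z^p$. Let $J'$
be the ideal of $\cO[\xi]$ generated by these $n$ monic polynomials, and put
$$
R=\cO[\xi]/\big(J'^\mu+(\Lambda')\big).
$$
This is a finite $\cO$-module. We check that it is free by showing that both of
its fibres have dimension $p^n\binom{\mu+n-2}{n-1}$. Over an algebraic closure of
$K'$, the ideal $J$ defines $p^n$ reduced points, whose coordinates $X_i$ are
transcendental over $\Fb$. At each of them
$\partial\Lambda/\partial X_i=\gamma_if'(X_i^p)\neq0$. This gives the dimension
of the generic fibre. For the special fibre, the polynomial ring in the $\xi_i$
is free of rank $p^n$ over the polynomial ring in the $\xi_i^p$. In the latter
ring, $Z^p$ has no constant term and a nonzero linear part. This gives the same
dimension.

The set of pairs $(h,\alpha)$ with $h<p$ and $\kappa(\alpha)\leq T$ is closed
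under lowering exponents. So the $K'$-span of the corresponding $P^hE_\alpha$
does not change when $P$, $Y_k$ and $X_i$ are replaced by the above multiples of
$P-P(z)$ and $Y_k-Y_k(z)$, and by $\xi_i$. Since $R$ is free, it suffices to show
that the reductions $Z^h\overline E_\alpha$ are linearly independent in the
special fibre of $R$.

Take a nontrivial combination of them, and let $h$ be the least exponent of $Z$
that occurs. Expand it in the coordinates $Z,\bar x_k,\bar y_k$. By Corollary
\ref{blocks}, the expansion contains a monomial in which $Z$ has exponent $h<p$
and whose degree is at most $h+2T<p\mu$. So the combination is not in
$(\xi_1,\dots,\xi_n)^{p\mu}+(Z^p)$. This ideal contains the ideal defining the
special fibre.
\end{proof}

\section{Positivity of the relations between the $f'(X_i)$}\label{pos}

Put $\ell=2L$. Call $a\in\FF_p^n$ \emph{regular} if every polynomial in $s$ of
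degree less than $d+\ell$ can be written as $\sum_ih_i(s)f'(s+a_i)$ with all
$\deg h_i\leq\ell$. This depends only on $a$ modulo $\FF_p\cdot(1,\dots,1)$.

\begin{lem}\label{regular}
The proportion of points $a\in\FF_p^n$ that are not regular is at most $1/d$.
\end{lem}

\begin{proof}
We use two standard facts. First, the mean multiplicity on $\FF_p^r$ of a nonzero
polynomial in $r$ variables is at most its degree divided by $p$ \cite{DKSS}.
Second, consider a function of $r$ independent random variables that changes by
at most $b$ when one variable is changed. Then it exceeds its mean by $x$ or more
with probability at most $\exp(-2x^2/(rb^2))$ \cite{McD}.

Put $N=d+\ell-1<p$. Let $\chi(a_1,\dots,a_r)$ be the codimension, in the
polynomials of degree at most $N$, of the span of the $s^jf'(s+a_i)$ with
$j\leq\ell$ and $i\leq r$. We claim that $\chi=0$ for generic $a_1,\dots,a_r$ in
$\Fb$. Replacing $(s,a)$ by $(s/\rho,a/\rho)$, clearing denominators and setting
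$\rho=0$ reduces this to the case $f=s^d$. In that case, suppose that a linear
form $\Phi$ kills the span. Then the polynomial $z\mapsto\Phi((s+z)^N)$ vanishes
to order at least $\ell+1$ at each $a_i$. If the $a_i$ are distinct it is zero,
as $r(\ell+1)>N$. Since $N<p$, this gives $\Phi=0$ and proves the claim.

So the coefficient matrix has a maximal minor that is a nonzero polynomial in
$a_1,\dots,a_r$. Its degree is at most $(N+1)(d-1)\leq2d^2$, and its multiplicity
at any point is at least $\chi$. Hence the mean of $\chi$ on $\FF_p^r$ is at most
$2d^2/p\leq r/8$. Changing one $a_i$ changes $\chi$ by at most $\ell+1$. Thus
$\chi>r/4$ has probability at most $\exp(-r/(32(\ell+1)^2))$.

Now adjoin $a_{r+1},\dots,a_{2r}$ one at a time. If the current span is proper,
let $\Phi\neq0$ kill it. The polynomials $z\mapsto\Phi(s^jf'(s+z))$, for
$j\leq\ell$, have degree less than $d$, and by the claim they are not all zero.
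So the next $a_i$ enlarges the span with probability at least $1-d/p\geq1/2$. By
comparison with $r$ tosses of a fair coin, if $\chi\leq r/4$ then the final span
is proper with probability at most $e^{-r/8}$. Since $r/L^2\geq d^{1/4}$, the two
exceptional probabilities add up to at most $1/d$ for large $d$.
\end{proof}

\subsection{}\label{curve}
The ring $\Fb[u,v,t,X]/(X_i^p-X_i^*)_i$ is free of rank $p^n$ over $\Fb[u,v,t]$.
On inverting $t$ it becomes $\Fb[u,t^{\pm1},X]$. So it is a domain, the equations
$X_i^p=X_i^*$ define an integral affine curve over $K$, and $J$ is a maximal ideal
of $K(t)[X]$. Over $t=0$ this curve is \'etale over the $t$-line, with the
$K$-rational points $X=a$ for $a\in\FF_p^n$. In particular it is geometrically
integral.

Let $\Gamma$ be its smooth projective model over an algebraic closure of $K$.
Write $[a]$ for the point $t=0$, $X=a$, and write $\infty$ for the polar divisor
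of $t$, which has degree $p^n$.

Consider any valuation of the function field for which $t$ has a pole, the $u_i$
are integral and the $v_i$ are units. Since $p>3$, the equation
$X_i^p=\gamma_iX_i+v_it^3$ gives
\begin{equation}\label{infty}
X_i^p/t^3\equiv v_i\quad\text{modulo the maximal ideal.}
\end{equation}
In particular the polar divisor of $X_i^p$ on $\Gamma$ is $3\infty$.

Put $\lambda_i=f'(X_i)^p$, and let $\mathbf e_1,\dots,\mathbf e_n$ be the
standard basis. Let $\cE\subset\cO_\Gamma^n$ be the subsheaf generated by the
vectors $\lambda_i\mathbf e_j-\lambda_j\mathbf e_i$ away from the poles of $t$,
and by these vectors divided by $\lambda_1$ at the poles of $t$. It is a vector
bundle whose generic fibre is the hyperplane $\sum_i\lambda_i\eta_i=0$.

\begin{prop}\label{ample}
There is a divisor $D$ on $\Gamma$ of degree at most $16Lp^n$ such that $\cE(D)$
is ample.
\end{prop}

\begin{proof}
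Let $U=\mathrm{Spec}\,\Fb[u_1,\dots,u_n,v_1^{\pm1},\dots,v_n^{\pm1}]$. Let $\cX$
be the closure in $\PP^1\times\PP^n\times U$ of the family of affine curves
$X_i^p=X_i^*$. By (\ref{infty}), each geometric fibre of $\cX\to U$ has only one
point outside the affine curve. The locus $t=0$ is a disjoint union of sections
$[a]$, and these are Cartier divisors on $\cX$.

Write $\cO(1)$ for the hyperplane bundle of $\PP^n$. View the $\lambda_i$ as
sections of $\cL=\cO(p(d-1))$, and let $\cG$ be the cokernel of their Koszul map
$$
\textstyle\bigwedge^3\cO^n\otimes\cL^{-2}\longrightarrow
\bigwedge^2\cO^n\otimes\cL^{-1}.
$$
Its formation commutes with pullback, and $\cG\otimes\cL$ is globally generated.
Where the $\lambda_i$ have no common zero, $\cG$ is the kernel of $\cO^n\to\cL$.
The pullback of $\cG$ to $\Gamma$ surjects onto $\cE$.

For $a\in\FF_p^n$, consider the line in $\PP^n$ parametrized by $X_i=s+a_i$. If
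$a$ is regular, then on this line the map $\cO^n\to\cO(d-1)$ given by the
$f'(s+a_i)$ is surjective, and its kernel $\cK$ satisfies $H^1(\cK(\ell))=0$. So
$\cK(\ell+1)$ is globally generated, and $\cG$ restricts to the Frobenius
pullback of $\cK$. Put $\ell_a=\ell+1$ if $a$ is regular and $\ell_a=d$
otherwise. In both cases $\cG\otimes\cO(p\ell_a)$ is globally generated on the
line. Define
$$
D=\sum_{a\in\FF_p^n}4\ell_a[a].
$$
By Lemma \ref{regular}, its degree on $\Gamma$ is at most
$4(\ell+2)p^n\leq16Lp^n$.

Consider the fibre of $\cX$ where all $u_i=0$ and all $v_i=1$. Its irreducible
components are the closures $\Gamma_a$ of the curves
$$
X_i=s+a_i,\qquad s^p-s=t^3,
$$
for $a\in\FF_p^n/\FF_p\cdot(1,\dots,1)$. The curve $\Gamma_a$ maps with degree
$3$ onto the line above. Thus on $\Gamma_a$ the bundle $\cO(p\ell_a)$ has degree
$3p\ell_a$, whereas $D$ has degree $4p\ell_a$. So the restriction of $\cG(D)$ to
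$\Gamma_a$ is a quotient of a direct sum of ample line bundles, and it is
therefore ample.

It follows that the tautological bundle of $\PP(\cG(D))\to U$ is ample on this
fibre, as ampleness can be tested on reduced irreducible components. For a proper
morphism of noetherian schemes, a line bundle that is ample on one fibre is ample
on all fibres over a neighbourhood \cite[4.7.1]{EGA}. Hence $\cG(D)$ is ample on
the generic fibre of $\cX$. Ampleness passes to extensions of the ground field,
finite pullbacks and quotients, so $\cE(D)$ is ample.
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{spread}]
Let $G$ be the set of $a\in\FF_p^n$ with $P(a)\in I$, and let $Q$ be as in
Proposition \ref{exist}. Then $\deg_tQ<25d$ and $\deg_XQ\leq dp+8LdM$. By
\ref{curve}, each monomial of $Q$ has polar divisor at most $\Delta\infty$ on
$\Gamma$, where
$$
\Delta=\lceil28d+24LdM/p\rceil\leq29d .
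$$
The polynomial $Q$ may vanish identically on $\Gamma$. We therefore pass to its
leading term along the hypersurface $\Lambda=0$.

Let $K_1=K(t)[X]/J$ be the function field of the affine curve, and let
$\eta=(\eta_1,\dots,\eta_n)$ be new variables. Define
$$
\Theta:K(t)[X]\longrightarrow K_1[[\eta]]
$$
to be the $\Fb$-algebra map that sends $v_i$ to $v_i+\eta_i$ and sends $u_i$,
$t$, $X_i$ to their classes in $K_1$. It maps $K$ into $K[[\eta]]$, and
$\Theta(X_i^*)=X_i^p+t^3\eta_i$. It induces the identity on residue fields and
sends the generators of $J$ to the $-t^3\eta_i$. So it identifies the $J$-adic
completion of $K(t)[X]$ with $K_1[[\eta]]$. Moreover $\Theta(\Lambda)=t^3\Psi$,
where
$$
\Psi(\eta)=t^{-3}\sum_i\big(f(X_i^p+t^3\eta_i)-f(X_i^p)\big)
=\sum_i\lambda_i\eta_i+\text{terms of higher degree in }\eta .
$$
By Theorem \ref{order} with $T=68dM$, the image of $\Theta(Q)$ in
$K_1[[\eta]]/(\Psi)$ has a finite order $\mu$, and
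$$
\mu<\frac{136\,dM}p+1\leq\frac d{7L}+1<p .
$$
Its leading form $\sigma$ is a nonzero form of degree $\mu$ on the hyperplane
$\sum_i\lambda_i\eta_i=0$. Let $\eta(\tau)$ be a formal arc with $\eta(0)=0$ and
$\Psi(\eta(\tau))=0$. Then $\sigma(\eta'(0))$ is the coefficient of $\tau^\mu$ in
$\Theta(Q)(\eta(\tau))$.

We claim that $\sigma$ maps local sections of $\cE$ to local sections of
$$
\cN=\cO_\Gamma\Big(\Delta\infty-M\sum_{a\in G}[a]\Big).
$$
Let $\cO$ be the local ring of a point of $\Gamma$.

Suppose first that the point is not a pole of $t$. Let $\theta$ generate the
ideal $(\lambda_1,\dots,\lambda_n)$ of $\cO$. A local section of $\cE$ has the
form $\theta\zeta$, with $\zeta\in\cO^n$ and $\sum_i\lambda_i\zeta_i=0$. The
polynomial $\theta^{-2}\Psi(\theta\eta)$ has coefficients in $\cO$, and one of
its linear coefficients $\lambda_i/\theta$ is a unit. By the formal implicit
function theorem, there is an arc $\eta(\tau)\in\cO[[\tau]]^n$ on $\Psi=0$ with
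$\eta(0)=0$ and $\eta'(0)=\theta\zeta$. As $\Theta(Q)\in\cO[[\eta]]$, we get
$\sigma(\theta\zeta)\in\cO$. If the point is $[a]$ with $P(a)=j\in I$, then
$$
\Theta(P(X^*)-j)=t^3\Psi+(P(X)-j)^p,\qquad (P(X)-j)^p\in t^p\cO .
$$
Since $p>M$, (\ref{ideal}) then gives $\sigma(\theta\zeta)\in t^M\cO$.

Suppose next that the point is a pole of $t$. By (\ref{infty}), the polynomial
$\Psi/\lambda_1$ has coefficients in $\cO$, and its coefficient of $\eta_1$ is
$1$. So again every local section of $\cE$ is the tangent vector of an arc in
$\cO[[\tau]]^n$ on $\Psi=0$. Here $\Theta(Q)\in t^\Delta\cO[[\eta]]$. This proves
the claim.

As $\mu<p$, polarizing $\sigma$ gives a nonzero map $\cE^{\otimes\mu}\to\cN$, and
hence a nonzero map
$$
\cE(D)^{\otimes\mu}\longrightarrow\cN(\mu D),
$$
with $D$ as in Proposition \ref{ample}. On a projective variety over an
algebraically closed field of characteristic $p$, tensor products of ample vector
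bundles are ample \cite{Barton}. A line bundle on $\Gamma$ that is a quotient of
an ample bundle has positive degree. Thus $\deg\cN(\mu D)\geq0$, and this also
holds when $\mu=0$. Dividing by $p^n$, we obtain
$$
100d\,\frac{\#G}{p^n}\leq\Delta+16L\mu\leq29d+\frac{16}7d+16L<50d .
$$
This is the first assertion.

For (\ref{saving}), write
$$
|S_f(p)|^ne^{i\vartheta}=S_f(p)^n=p^{-n}\sum_{a\in\FF_p^n}e^{2\pi iP(a)/p}.
$$
Let $I$ be the set of $j\in\FF_p$ for which $2\pi j/p$ lies within $\pi/25$ of
$\vartheta$ modulo $2\pi$. Then $\#I\leq p/25+1\leq p/24$. The first assertion
gives $|S_f(p)|^n\leq\frac12(1+\cos\frac\pi{25})$. Since $n\leq3d/L$, this proves
(\ref{saving}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{large}]
We take $C$ so large that $p\geq4d$. First let $m=1$, and let $d'\geq1$ be the
degree of $f$ modulo $p$. It suffices to show $|S_f(p)|\leq p^{-1/d'}$. Weil's
bound \cite{Weil} states that $|S_f(p)|\leq(d'-1)p^{-1/2}$. This is enough when
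$d'\leq2$ or $p\geq d'^6$. So assume $p<d'^6$. By enlarging $C$, we can then
force $d'$ to exceed any given absolute constant. For $C$ large, Theorem
\ref{spread} therefore applies in degree $d'$ with
$L=\lceil6c^{-1}\log d'\rceil$. It gives
$$
|S_f(p)|\leq d'^{-6/d'}\leq p^{-1/d'} .
$$

The passage to $m\geq2$ is the classical induction of Hua and Nechaev, which we
recall. A class $x\equiv a\bmod p$ contributes zero unless $a$ is a root of $f'$
modulo $p$. Let $e_a\geq1$ be the multiplicity of such a root, so that
$\sum_ae_a\leq d-1$. Write $f(a+py)-f(a)=p^{s_a}f_a(y)$ with $f_a$ primitive
modulo $p$. Then $s_a\geq1$, and the coefficient of $y^{e_a+1}$ shows that
$s_a\leq e_a+1$. The class contributes at most $p^{-1}p^{-(m-s_a)/d}$ in absolute
value. This holds by induction if $s_a<m$, and trivially otherwise. So it
suffices to show that
$$
\sum_ap^{(e_a+1)/d}\leq p .
$$
The function $x\mapsto p^{(x+1)/d}/x$ is convex for $x>0$. On $[1,d-1]$ it is
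therefore at most $\max(p^{2/d},p/(d-1))$, and this equals $p/(d-1)$ because
$p\geq4d$. Multiplying by $e_a$ and summing over $a$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{linear}]
By the Chinese remainder theorem, $S_f(q)$ is a product of sums $S_{b_pf}(p^m)$
over the prime powers $p^m$ exactly dividing $q$, with $p\nmid b_p$. Let
$x\geq d$ be such that $q$ has no prime factor with $x<p<Cd\log d$. Use
Proposition \ref{small} for $p\leq x$ and Theorem \ref{large} for the other
primes. The estimates of Chebyshev and Mertens give
$$
q^{1/d}|S_f(q)|\leq
\exp\sum_{p\leq x}\Big(\frac{\log p}{p-1}+\frac{2\log(pd)}d\Big)
\leq x\,e^{O(x/d)} .
$$
The choice $x=Cd\log d$ is allowed for every $q$ and gives $H(d)\leq d^A$. The
choice $x=d$ gives the corollary.
\end{proof}

\section{Comparison with earlier approaches}

The proof of Theorem \ref{spread} is a form of Stepanov's method \cite{Stepanov},
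\cite{Bombieri}: one constructs a function with few poles and with zeros of high
order at many rational points. In the classical form of the method, the function
is known to be nonzero because the degree in $x$ of a polynomial in $x$ and $x^p$
is kept below $p$. This restriction is far too strong when $p$ is close to $d$.

Treating Taylor coefficients as additional variables, with weights growing with
the order of the derivative, is the idea by which Reed--Solomon codes were list
decoded up to capacity in \cite{BCPZZ}; see also Jeronimo \cite{Jeronimo}. In
Section \ref{aux} only $Y_0,\dots,Y_r$, with $r$ about $d/L$, serve as free
variables, while the expansion of $P(X^*)$ is used up to order $100d$. The ratio
of these two numbers accounts for the factor $L$ in (\ref{saving}).

The price is that $Q$ may vanish on the curve $\Gamma$. As in Diophantine
approximation, we then use its first nonzero derivative. Theorem \ref{order}
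shows that $O(d^2/p+1)$ derivatives suffice. Proposition \ref{ample} shows that a
derivative along the level sets of $P$ costs only $O(L)$ in the degree, instead
of the obvious $O(d)$. The path (\ref{path}) is shaped for these two steps. Its
term $u_it(1-t)X_i$ separates the blocks in Section \ref{mult}, and its term
$v_it^3$ keeps the behaviour at infinity constant in Section \ref{pos}.

We do not determine the best exponent $A$. By Corollary \ref{linear}, the gap
between the two bounds of Theorem \ref{main} is due only to the primes between
$d$ and $Cd\log d$. Theorem \ref{large} cannot hold for all of them: for $p=2d+1$
and $f=x^d$ one has $|S_f(p)|=1-O(p^{-2})$, which exceeds $p^{-1/d}$ for large
$p$. If Theorem \ref{large} held for all $p\geq Cd$, the proof above would show
that $H(d)$ has the exact order $d$. This remains open.

\end{document}
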